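\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Dec}{\mathrm{Dec}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\bfe}{\mathbf{e}}
\newcommand{\bft}{\mathbf{t}}
\newcommand{\bfs}{\mathbf{s}}
\newcommand{\bfm}{\mathbf{m}}
\newcommand{\bfn}{\mathbf{n}}
\newcommand{\dif}{\,\mathrm{d}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\supp}{supp}

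\begin{document}
\title[Decoupling for convex curves]{Sharp decoupling for convex curves\\ with arbitrary scaling exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove sharp $\ell^2L^p$ decoupling inequalities for non-smooth convex curves in $\R^d$. If arcs of length $\delta$ have dimensions $\delta^{e_1}\times\dots\times\delta^{e_d}$, then the critical exponent is $2(e_1+\dots+e_d)$. Every real number $\geq d(d+1)$ occurs in this way.

The result applies, outside a set of arbitrarily small length, to limit curves of Hitchin representations. Their critical exponent is given by Lyapunov exponents, and it equals the Bourgain--Demeter--Guth exponent $d(d+1)$ only in the Fuchsian case.
\end{abstract}
\maketitle

\section{Introduction}
Bourgain, Demeter, and Guth \cite{BDG16} showed that $\ell^2L^p$ decoupling for the moment curve in $\R^d$ holds exactly for $2\le p\le d(d+1)$. The case $d=2$ is due to Bourgain and Demeter \cite{BD15}. Thiele asked for an extension of the latter result to general convex curves, and Roy \cite{Roy25} proved that all convex curves in the plane decouple in $L^6$. As pointed out in \cite{Roy25}, some curves of low regularity decouple in a larger range. This raises the problem of finding the critical exponent of a given non-smooth convex curve. We solve it, in every dimension, for curves whose arcs obey a power law. When the power law only holds almost everywhere, a set of small length has to be removed.

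Sections~\ref{sec:bilinear} and~\ref{sec:induction} contain the induction on scales. It closes for arbitrary real exponents because of the symmetry \eqref{eq:symmetry}. Its geometric input is proved in Section~\ref{sec:transverse}, where an inequality for totally non-negative matrices takes the place of Wronskians. Section~\ref{sec:lower} gives the matching lower bounds, and Section~\ref{sec:hitchin} treats limit curves.

\subsection{Notation and statement of the main result}
Let $v:[0,1)\to\R^d$ be integrable and $\gamma(t)=\gamma(0)+\int_0^t v$. We call $\gamma$ \emph{convex} if
\begin{equation}\label{eq:convex}
\det(v(t_1),\dots,v(t_d)),\qquad t_1<\dots<t_d,
\end{equation}
is always $\ge0$ or always $\le 0$. For example, the graph of a convex Lipschitz function is a convex curve in $\R^2$. The shape of the arc over an interval $I$ is described by the compact symmetric convex set
\[
Z(I):=\Bigl\{\int_I g(t)v(t)\dif t \ :\ g:I\to[-1,1]\text{ measurable}\Bigr\}.
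\]
It contains $\gamma(I)-\gamma(I)$. For the moment curve it is comparable to the usual box of dimensions $|I|\times\dots\times|I|^d$.

Dyadic intervals are half-open, and $\delta\in(0,1]$ is always a power of $2$. For $A\subset[0,1)$, let $\calP(A,\delta)$ be the set of dyadic intervals of length $\delta$ that meet $A$. For $\Lambda\ge1$ put
\[
\theta_\Lambda(I):=\gamma(\overline I)+\Lambda Z(I).
\]
We denote by $\Dec_p(A,\delta,\Lambda)$ the best constant $C$ in the inequality
\begin{equation}\label{eq:dec}
\Bigl\|\sum_{I\in\calP(A,\delta)}f_I\Bigr\|_{L^p(\R^d)}
\le C\Bigl(\sum_{I\in\calP(A,\delta)}\|f_I\|_{L^p(\R^d)}^2\Bigr)^{1/2}
\end{equation}
for Schwartz functions with $\supp\widehat{f_I}\subset\theta_\Lambda(I)$, and we write $\Dec_p(A,\delta):=\Dec_p(A,\delta,1)$.

Fix a vector $\bfe=(e_1,\dots,e_d)$ of real numbers with $1=e_1<e_2\le\dots\le e_d$. Let
\[
\kappa_l:=e_1+\dots+e_l,\qquad \kappa_0:=0,\qquad \kappa:=\kappa_d,\qquad D_r:=\diag(r^{e_1},\dots,r^{e_d}).
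\]
The closed Euclidean unit ball is denoted by $B$, and $I_n(t)$ is the dyadic interval of length $2^{-n}$ that contains $t$.

\begin{definition}
The curve $\gamma$ \emph{has exponents $\bfe$ at $t$} if the semi-axes of the John ellipsoid of $Z(I_n(t))$ have lengths $2^{-ne_j+o(n)}$, $1\le j\le d$, as $n\to\infty$.

A set $A$ is \emph{$(\delta,\Lambda)$-regular} (for $\gamma$ and $\bfe$) if for every $t\in A$ there is $L_t\in\mathrm{GL}_d(\R)$ such that
\begin{equation}\label{eq:regular}
\Lambda^{-1}L_tD_{|I|}B\subset Z(I)\subset\Lambda L_tD_{|I|}B
\end{equation}
for all dyadic intervals $I\ni t$ with $\delta\le|I|\le1$. It is \emph{uniformly regular} if it is $(\delta,\delta^{-o(1)})$-regular as $\delta\to0$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\gamma$ be a convex curve in $\R^d$, let $2\le p<\infty$ and $\epsilon>0$, and put
\[
\Gamma:=\max\Bigl(0,\frac12-\frac{e_1+\dots+e_d}{p}\Bigr).
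\]
\begin{enumerate}
\item\label{it:upper} If $A$ is uniformly regular, then $\Dec_p(A,\delta)\lesssim\delta^{-\Gamma-\epsilon}$.
\end{enumerate}
Suppose in addition that $\gamma$ has exponents $\bfe$ at almost every point.
\begin{enumerate}\setcounter{enumi}{1}
\item\label{it:egorov} There are uniformly regular sets with measure arbitrarily close to $1$.
\item\label{it:lower} If $A$ is any set of positive measure, then $\Dec_p(A,\delta)\gtrsim\delta^{-\Gamma+\epsilon}$.
\end{enumerate}
\end{theorem}
The implicit constants do not depend on $\delta$. We call $2\kappa$ the \emph{critical exponent}. It can be computed explicitly in the following cases.

\begin{example}\label{ex:takagi}
Let $d\ge2$ and $0<a\le1/2$. For $t=\sum_{j\ge1}\varepsilon_j2^{-j}$, where the binary expansion does not end in ones, put $h(t):=\sum_{j\geq1}\varepsilon_ja^j$. Let $G$ be the $(d-2)$-fold integral of $h$ starting at $0$, and
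\[
v(t):=(1,t,\dots,t^{d-2},G(t)).
\]
In Appendix~\ref{sec:takagi} we check that $\gamma$ is convex and that all of $[0,1)$ is uniformly regular, with $\bfe=(1,2,\dots,d-1,d-1+\log_2\frac1a)$. The critical exponent of the whole curve is therefore
\[
(d-1)(d+2)+2\log_2\tfrac1a,
\]
and this takes every value in $[d(d+1),\infty)$. For $a=1/2$ we recover the theorem of \cite{BDG16}. For $d=2$ these curves are affine images of the graphs of the Takagi--Landsberg functions $\sum_{j\ge0}(a/2)^j\operatorname{dist}(2^jt,\mathbb Z)$.
\end{example}

\begin{example}\label{ex:salem}
Let $0<a<1$, let $\mu_a$ be the law of a number whose binary digits are independent and equal to $1$ with probability $a$, and let $v(t):=(1,\mu_a[0,t])$. Then $\gamma$ is a strictly convex $C^1$ curve. For a dyadic interval $I=[c,c+r)$ we have
\[
Z(I)=\begin{pmatrix}1&0\\ \mu_a[0,c]&1\end{pmatrix}\begin{pmatrix}r&0\\0&r\mu_a(I)\end{pmatrix}Z([0,1)).
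\]
By the law of large numbers, $\mu_a(I_n(t))=(a(1-a))^{n/2+o(n)}$ for Lebesgue almost every $t$. Hence the critical exponent is
\[
4+\log_2\frac1{a(1-a)}.
\]
For $a\neq1/2$, the upper bound in Theorem~\ref{thm:main} is false with $A=[0,1)$, see Remark~\ref{rem:necessary}.
\end{example}

\subsection{Consequences for Hitchin representations}
Let $\Sigma$ be a closed oriented hyperbolic surface and $d\ge2$. A representation $\rho:\pi_1\Sigma\to\mathrm{PSL}_{d+1}(\R)$ is \emph{Fuchsian} if it is the composition of a discrete faithful representation in $\mathrm{PSL}_2(\R)$ with the irreducible representation. It is \emph{Hitchin} if it can be deformed to a Fuchsian one. Labourie \cite{Lab06} associated to a Hitchin representation a H\"older continuous equivariant map $\xi=(\xi^1\subset\dots\subset\xi^d)$ from $\partial\mathbb H^2$ to the full flags in $\R^{d+1}$. Distinct points are sent to transverse flags. The \emph{limit curve} $\xi^1(\partial\mathbb H^2)\subset\R\mathbb P^d$ is of class $C^1$, with tangent lines $\xi^2$. It is smooth only when $\rho$ is Fuchsian \cite[Theorem D]{PS17}.

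\begin{theorem}\label{thm:hitchin}
Let $\rho$ be a Hitchin representation and $y\in\partial\mathbb H^2$. Let $\gamma$ be a compact arc of the limit curve in the affine chart $\R\mathbb P^d\setminus\mathbb P\xi^d(y)$, parametrized with constant speed. Then $\gamma$ is convex and has exponents $\bfe(\rho)$ almost everywhere, where $\bfe(\rho)$ depends only on $\rho$. Hence Theorem~\ref{thm:main} applies to $\gamma$. The critical exponent satisfies
\[
2\kappa(\rho)\ge d(d+1),
\]
with equality if and only if $\rho$ is Fuchsian.
\end{theorem}
The numbers $e_j(\rho)$ are ratios of Lyapunov exponents, see \eqref{eq:lyapunov}.

\subsection{Consequences for systems of Vinogradov type}
Let $b\ge2$ be an integer. Let $h_b(m)$ be the number obtained by reading the binary digits of $m$ in base $b$, and $S_b(m):=\sum_{0\le i<m}h_b(i)$. This is a convex sequence that grows like $m^{1+\log_2b}$.

\begin{corollary}\label{cor:digits}
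For every integer $s\geq1$ and every $\epsilon>0$, the system
\[
\sum_{i=1}^s(m_i-n_i)=0,\qquad \sum_{i=1}^s\bigl(S_b(m_i)-S_b(n_i)\bigr)=0
\]
has $O\bigl(N^{s+\epsilon}+N^{2s-2-\log_2b+\epsilon}\bigr)$ solutions in integers $0\le m_i,n_i<N$.
\end{corollary}
Up to the $\epsilon$, the first term is attained by diagonal solutions and the second by the Cauchy--Schwarz inequality. For $b=2$ this is the quadratic Vinogradov system. For $b=4$ we obtain a sequence of cubic growth with the eighth moment bound that is conjectured for $(m,m^3)$, see \cite{Bou93}.

\subsection{Relation to previous works}
The universal $L^6$ estimate in \cite{Roy25} is proved by the high/low method. Cushman, Demeter, and Wu \cite{CDW26} obtained $L^6$ decoupling for arbitrary partitions of the parabola by an interlacing argument, which also applies to strictly convex curves. Exponents beyond the classical ones are known for sets with restricted digits, in the work of Biggs \cite{Big23} and of Chang, de Dios Pont, Greenfeld, Jamneshan, Li, and Madrid \cite{CDG22}. The examples in \cite{Roy25} are derived from \cite{CDG22}. In these results the gain comes from the additive sparseness of a parameter set of measure zero. In Theorem~\ref{thm:main} the parameter set can be a whole interval, and the gain comes from the shape of the arcs.

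Our proof is by induction on $d$ and has three parts.
\begin{enumerate}
\item We use the asymmetric bilinear constants and the H\"older step of Guo, Li, Yung, and Zorin-Kranich \cite{GLYZ21}, who treated $e_j=j$. Their argument is modelled on Wooley's nested efficient congruencing \cite{Woo19}.
\item We reduce the iteration to finitely many linear inequalities for the difference quotients \eqref{eq:alpha}, and we sum these against a fixed vector of the coefficient matrix. This technique is taken from Guo and Zorin-Kranich \cite[Section 3]{GZ20}, who attribute the difference quotients to Tao.
\item We prove that suitable projections of a convex curve are again convex and regular (Proposition~\ref{prop:projection}). For the moment curve this is a computation with Vandermonde determinants. Our curves need not have two derivatives, and we use Fischer's inequality instead.
\end{enumerate}
The new ingredients are the third part and the identity \eqref{eq:symmetry}, which shows that the linear system has a fixed vector for every $\bfe$.

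\subsection{Open problems}
We do not determine the critical exponent of the whole curve in Example~\ref{ex:salem} or in Theorem~\ref{thm:hitchin}. Remark~\ref{rem:necessary} shows that it can be affected by null sets of points with atypical exponents. It would also be interesting to treat hypersurfaces, such as boundaries of strictly convex divisible domains.

\section{Reduction of linear to bilinear decoupling}\label{sec:bilinear}
We will deduce the upper bound in Theorem~\ref{thm:main} from a statement at a fixed scale. A \emph{datum} consists of a convex curve $\gamma$ in $\R^d$, a scale $\delta$, a number $\Lambda\ge2$, and a non-empty $(\delta,\Lambda)$-regular set $A$.

\begin{theorem}\label{thm:finite}
For every $\epsilon>0$ there is $C=C(\bfe,\epsilon)$ such that every datum satisfies
\[
\Dec_{2\kappa}(A,\delta,\Lambda)\le\Lambda^C\delta^{-\epsilon}.
\]
\end{theorem}

Suppose first that $d=1$. Then $\gamma$ is monotone, and we may assume that its total length is $1$. By \eqref{eq:regular}, the intervals $\gamma(I)$, $I\in\calP(A,\delta)$, have lengths between $\Lambda^{-2}\delta$ and $\Lambda^2\delta$. Their interiors are disjoint, so the sets $\theta_\Lambda(I)$ have overlap $O(\Lambda^5)$. Since $2\kappa=2$, the claim follows from Plancherel's theorem.

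Until the end of Section~\ref{sec:system} we fix $d\ge2$ and $p=2\kappa$, and we assume Theorem~\ref{thm:finite} for $(e_1,\dots,e_l)$ with $l<d$. The letter $K\geq4$ denotes a power of $2$. We write $X\lessapprox Y$ if $X\le\Lambda^CY$ with $C$ depending only on $\bfe$, $K$, and the exponents in the statement at hand, such as $\epsilon$. We write $X\approx Y$ if $X\lessapprox Y\lessapprox X$.

A dyadic interval is \emph{active} if it meets $A$ and has length at least $\delta$. Given functions as in \eqref{eq:dec} and an active interval $J$, let
\[
f_J:=\sum_{I\in\calP(A\cap J,\delta)}f_I,\qquad
\calN(J):=\Bigl(\sum_{I\in\calP(A\cap J,\delta)}\|f_I\|_p^2\Bigr)^{1/2}.
\]
The sets $\theta_\Lambda$ are nested, so $\supp\widehat{f_J}\subset\theta_\Lambda(J)$.

\subsection{Affine scaling}
Let $\mathcal D(\delta,\Lambda)$ be the supremum of $\Dec_p(A,\delta,\Lambda)$ over all data with given $\delta$ and $\Lambda$. By the Cauchy--Schwarz inequality, $\mathcal D(\delta,\Lambda)\le\delta^{-1/2}$. Let $\eta\in[0,1/2]$ be the infimum of all $\eta'\geq0$ for which $\mathcal D(\delta,\Lambda)\lessapprox\delta^{-\eta'}$. We have to prove that $\eta=0$.

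Let $J$ be active, and reparametrize $\gamma|_J$ affinely by $[0,1)$. This does not change the sets $Z(I)$ and $\theta_\Lambda(I)$. The set corresponding to $A\cap J$ is $(\delta/|J|,\Lambda)$-regular, with matrices $L_tD_{|J|}$. Therefore
\begin{equation}\label{eq:rescale}
\|f_J\|_p\le\mathcal D(\delta/|J|,\Lambda)\,\calN(J).
\end{equation}
Convexity, regularity, and the decoupling constants are invariant under invertible linear maps of $\R^d$. By John's theorem we may thus always assume that
\begin{equation}\label{eq:normal}
B\subset Z([0,1))\subset\sqrt d\,B.
\end{equation}
Then $\int_0^1|v|\lesssim1$, and \eqref{eq:regular} with $I=[0,1)$ gives $\|L_t^{\pm1}\|\lesssim\Lambda$ for $t\in A$.

\subsection{Transversality}
Let $\delta\le1/K$. Two active intervals of length $1/K$ are \emph{separated} if there are two further active intervals of length $1/K$, one between them and one to the right of both. This relation is symmetric.

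\begin{proposition}\label{prop:projection}
Assume \eqref{eq:normal}. Let $I_*,J_*$ be separated, let $J\subset J_*$ be active, and let $1\le l<d$. Then there is an orthogonal projection $\Pi$ onto a subspace $H\subset\R^d$ of dimension $l$ with the following properties.
\begin{enumerate}
\item\label{it:thin} The diameter of $\Pi Z(J)$ is $\lessapprox|J|^{e_{d-l+1}}$.
\item\label{it:convex} The restriction of $\Pi\gamma$ to $I_*$ is a convex curve in $H$.
\item\label{it:shape} Let $D'_r:=\diag(r^{e_1},\dots,r^{e_l})$. For every $t\in A\cap I_*$ there is a linear isometry $O_t:\R^l\to H$ such that, for all active intervals $I$ with $t\in I\subset I_*$,
\[
\Lambda^{-C}O_tD'_{|I|}B\subset\Pi Z(I)\subset\Lambda^CO_tD'_{|I|}B,\qquad C=C(\bfe,K).
\]
\end{enumerate}
\end{proposition}
We postpone the proof to Section~\ref{sec:transverse}.

\subsection{Bourgain--Guth argument}
The next lemma is a simple instance of the argument in \cite{BG11}.

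\begin{lemma}\label{lem:BG}
Let $\beta>0$. Suppose that for every $K$ we have
\begin{equation}\label{eq:broad}
\bigl\||f_{I_*}f_{J_*}|^{1/2}\bigr\|_p\lessapprox\delta^{-\beta}\calN([0,1))
\end{equation}
for all data with $\delta\le1/K$, all functions $f_I$, and all separated $I_*,J_*$. Then $\eta\le\beta$.
\end{lemma}
\begin{proof}
Fix $K$ with $K^\beta\ge10$, and let $I_1,\dots,I_n$ be the active intervals of length $1/K$ from left to right. We claim that, pointwise,
\begin{equation}\label{eq:pointwise}
\sum_{i\le n}|f_{I_i}|\le5\max_{i\le n}|f_{I_i}|+K^{3/2}\sum_{I_*,J_*\text{ separated}}|f_{I_*}f_{J_*}|^{1/2}.
\end{equation}
We may assume $n\ge2$. At a given point, let $k$ maximize $|f_{I_k}|$ among $k<n$. Suppose that some $j<n$ satisfies $|j-k|\ge2$ and $|f_{I_j}|\ge|f_{I_k}|/K$. Then $I_j,I_k$ are separated and $\sum_{i<n}|f_{I_i}|\le K^{3/2}|f_{I_j}f_{I_k}|^{1/2}$. If there is no such $j$, then $\sum_{i<n}|f_{I_i}|\le4|f_{I_k}|$. This proves \eqref{eq:pointwise}.

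Taking $L^p$ norms and using \eqref{eq:rescale} and \eqref{eq:broad}, we obtain
\[
\delta^\beta\mathcal D(\delta,\Lambda)\le 5\delta^\beta\mathcal D(K\delta,\Lambda)+\Lambda^C\le\tfrac12(K\delta)^\beta\mathcal D(K\delta,\Lambda)+\Lambda^C
\]
for $\delta\le1/K$. For $\delta>1/K$ we have $\mathcal D(\delta,\Lambda)\le K^{1/2}$. By induction, $\delta^\beta\mathcal D(\delta,\Lambda)\le K^{1/2}+2\Lambda^C$ for all $\delta$.
\end{proof}

\section{Induction on scales}\label{sec:induction}
We assume for a contradiction that $\eta>0$.

\subsection{Notation}
For $\delta\le1/K$ and $0\le a\le1$, let $\delta_a$ be the largest power of $2$ that does not exceed $\min(\delta^a,1/K)$. Then $\delta_a$ is non-increasing in $a$, and $\max(\delta,\delta^a/(2K))\le\delta_a\le\delta^a$.

For $0\le l<d$ and $a,b\in[0,1]$, let $\beta_l(a,b)$ be the infimum of all $\beta\in\R$ such that, for every $K$,
\begin{equation}\label{eq:beta}
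\Bigl(\int_{\R^d}|f_I|^{2\kappa_l}|f_J|^{p-2\kappa_l}\Bigr)^{1/p}
\lessapprox\delta^{-\beta}\calN(I)^{\kappa_l/\kappa}\calN(J)^{1-\kappa_l/\kappa}.
\end{equation}
This is required for all data with $\delta\le1/K$, all functions as in \eqref{eq:dec}, all separated $I_*,J_*$, and all active $I\subset I_*$ and $J\subset J_*$ with $|I|=\delta_a$ and $|J|=\delta_b$.

\subsection{Entering and exiting the iteration}
\begin{lemma}
For $0\le l<d$ and $a,b\in[0,1]$ we have
\begin{equation}\label{eq:exit}
\beta_l(a,b)\le\eta\Bigl(1-\frac{\kappa_l}{\kappa}a-\Bigl(1-\frac{\kappa_l}{\kappa}\Bigr)b\Bigr).
\end{equation}
If $l\geq1$, then also
\begin{equation}\label{eq:enter}
\beta_l(a,b)\ge\eta-a-b.
\end{equation}
\end{lemma}
\begin{proof}
H\"older's inequality and \eqref{eq:rescale} give \eqref{eq:exit}. For \eqref{eq:enter}, put $r:=2\kappa_l$ and $q:=p-r$. By the Cauchy--Schwarz inequality,
\[
\int|f_{I_*}f_{J_*}|^{p/2}\le\Bigl(\int|f_{I_*}|^r|f_{J_*}|^q\Bigr)^{1/2}\Bigl(\int|f_{J_*}|^r|f_{I_*}|^q\Bigr)^{1/2}.
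\]
In the first factor, split $I_*$ into at most $2\delta^{-a}$ intervals $I$ of length $\delta_a$, and $J_*$ into at most $2\delta^{-b}$ intervals $J$ of length $\delta_b$. This gives
\[
\int|f_{I_*}|^r|f_{J_*}|^q\le(4\delta^{-a-b})^p\max_{I,J}\int|f_I|^r|f_J|^q.
\]
The second factor is symmetric. Hence \eqref{eq:broad} holds for every $\beta>\beta_l(a,b)+a+b$. Lemma~\ref{lem:BG} now shows that $\eta\le\max(0,\beta_l(a,b)+a+b)$, and $\eta>0$ by assumption.
\end{proof}

\subsection{Lower dimensional decoupling}
For $1\le l<d$ let
\[
\lambda_l:=\frac{e_{d-l+1}}{e_l}.
\]

\begin{lemma}\label{lem:step}
If $1\le l<d$, $b\le1$, and $0\le a\le\lambda_lb\le1$, then $\beta_l(a,b)\le\beta_l(\lambda_lb,b)$.
\end{lemma}
\begin{proof}
Let $I,J$ be as in \eqref{eq:beta}, and put $r:=2\kappa_l$, $q:=p-r$, and $\sigma:=\delta_{\lambda_lb}$. Then $r,q\ge2$ and $\delta\le\sigma\le|I|$. Moreover, $|J|^{e_{d-l+1}}\lessapprox\sigma^{e_l}$. Let $\Pi$ and $H$ be given by Proposition~\ref{prop:projection}. By property \eqref{it:thin}, the set $\Pi\theta_\Lambda(J)$ lies in a ball of radius $\tau:=\Lambda^C\sigma^{e_l}$.

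Define
\[
w(y):=\tau^l(1+\tau|y|)^{-l-1}\quad(y\in H),\qquad
F(x):=\int_H|f_J(x-y)|^qw(y)\dif y\quad(x\in\R^d).
\]
The restriction of $f_J$ to each translate of $H$ has Fourier support in a ball of radius $\tau$. It is thus reproduced by convolution with a kernel that is $O(w)$, and H\"older's inequality gives $|f_J(x+y)|^q\lesssim F(x)$ for $y\in H$ with $|y|\le1/\tau$. Choose a Schwartz function $\psi$ on $H$ with $\supp\widehat\psi\subset\tau B$, $|\psi|\ge1$ on $\tau^{-1}B$, and $\tau^l|\psi|^r\lesssim w$. Averaging over translations by $y$, we find
\begin{equation}\label{eq:slices}
\int_{\R^d}|f_I|^r|f_J|^q\lesssim\int_{\R^d}F(x)\,\tau^l\int_H|f_I(x+y)\psi(y)|^r\dif y\dif x.
\end{equation}

Let $I'$ range over $\calP(A\cap I,\sigma)$. By property \eqref{it:shape}, $\Pi Z(I')$ contains the ball of radius $\Lambda^{-C}\sigma^{e_l}$ in $H$. Hence, for fixed $x$, the function $y\mapsto f_{I'}(x+y)\psi(y)$ has Fourier support in
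\[
\Pi\theta_\Lambda(I')+\tau B\subset\Pi\gamma(\overline{I'})+\Lambda^{C'}\Pi Z(I').
\]
By properties \eqref{it:convex} and \eqref{it:shape}, after reparametrization the curve $\Pi\gamma|_I$ and the set $A\cap I$ form a datum for $(e_1,\dots,e_l)$ with parameters $\sigma/|I|$ and $\Lambda^{C'}$, provided that $C'$ is large enough. Its critical exponent is $r$. We apply the inductive hypothesis to the inner integral in \eqref{eq:slices}, and then Minkowski's inequality in $L^{r/2}(F\dif x)$. The result is
\[
\int|f_I|^r|f_J|^q\lessapprox\delta^{-\epsilon}\Bigl(\sum_{I'}\Bigl(\int_H(w*w)(y)\int_{\R^d}|f_{I'}(x)|^r|f_J(x-y)|^q\dif x\dif y\Bigr)^{2/r}\Bigr)^{r/2}.
\]
Translating the summands of $f_J$ changes neither their Fourier supports nor $\calN(J)$. So the innermost integral is $\lessapprox\delta^{-p\beta}\calN(I')^r\calN(J)^q$ for every $\beta>\beta_l(\lambda_lb,b)$. Since $\int_Hw*w\lesssim1$ and $\sum_{I'}\calN(I')^2=\calN(I)^2$, the lemma follows.
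\end{proof}

\subsection{A finite system of inequalities}\label{sec:system}
For $1\le l\le d$ define
\[
\vartheta_l:=\frac{e_l}{\kappa-\kappa_{d-l}-\kappa_{l-1}}.
\]
Since $\kappa-\kappa_{d-l}\ge\kappa_l$, we have $0<\vartheta_l\le1$. In particular, $\vartheta_1=1/e_d<1$ and $\vartheta_d=1$. The denominator does not change when $l$ is replaced by $d-l+1$. Therefore
\begin{equation}\label{eq:symmetry}
\lambda_l\vartheta_l=\vartheta_{d-l+1},\qquad1\le l<d.
\end{equation}
By the choice of $\vartheta_l$ we have $\kappa_l=\vartheta_l(\kappa-\kappa_{d-l})+(1-\vartheta_l)\kappa_{l-1}$. For $1\le l<d$, H\"older's inequality thus gives
\[
\int|f_I|^{2\kappa_l}|f_J|^{p-2\kappa_l}
\le\Bigl(\int|f_J|^{2\kappa_{d-l}}|f_I|^{p-2\kappa_{d-l}}\Bigr)^{\vartheta_l}
\Bigl(\int|f_I|^{2\kappa_{l-1}}|f_J|^{p-2\kappa_{l-1}}\Bigr)^{1-\vartheta_l},
\]
so that
\begin{equation}\label{eq:holder}
\beta_l(a,b)\le\vartheta_l\beta_{d-l}(b,a)+(1-\vartheta_l)\beta_{l-1}(a,b).
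\end{equation}

For small $b>0$, put $\tilde\beta_l(b):=\beta_l(\lambda_lb,b)$ if $1\le l<d$, and $\tilde\beta_0(b):=\eta(1-b)$. We use \eqref{eq:holder} with $a=\lambda_lb$. Lemma~\ref{lem:step} applies to the first term on the right because
\[
\lambda_{d-l}\lambda_l=\frac{e_{l+1}}{e_l}\cdot\frac{e_{d-l+1}}{e_{d-l}}\ge1.
\]
For $l\ge2$ it applies to the second term because $\lambda_l\le\lambda_{l-1}$. For $l=1$ we use \eqref{eq:exit} instead. In all cases,
\begin{equation}\label{eq:recursion}
\tilde\beta_l(b)\le\vartheta_l\tilde\beta_{d-l}(\lambda_lb)+(1-\vartheta_l)\tilde\beta_{l-1}(b).
\end{equation}
Now let
\begin{equation}\label{eq:alpha}
\alpha_l:=\liminf_{b\to0}\frac{\eta-\tilde\beta_l(b)}{b},\qquad0\le l<d.
\end{equation}
Then $\alpha_0=\eta$. For $l\ge1$, the bounds \eqref{eq:exit} and \eqref{eq:enter} give $0\le\alpha_l\le1+\lambda_l$. From \eqref{eq:recursion} and \eqref{eq:symmetry} we obtain
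\[
\alpha_l\ge\vartheta_{d-l+1}\alpha_{d-l}+(1-\vartheta_l)\alpha_{l-1},\qquad1\le l<d.
\]
We add these inequalities and use $\vartheta_d=1$:
\[
\sum_{l=1}^{d-1}\alpha_l\ge\sum_{m=1}^{d-1}\vartheta_{m+1}\alpha_m+\sum_{m=0}^{d-2}(1-\vartheta_{m+1})\alpha_m
=\sum_{m=1}^{d-1}\alpha_m+(1-\vartheta_1)\eta.
\]
All terms are finite and $\vartheta_1<1$, so $\eta\le0$. This contradiction proves Theorem~\ref{thm:finite}.

\subsection{Proof of the upper bounds in Theorem~\ref{thm:main}}
We will twice use the following fact: a symmetric convex subset of $RB\subset\R^m$ with volume $V$ contains the ball $c_mVR^{1-m}B$.

\begin{proof}[Proof of part \eqref{it:upper}]
By John's theorem, for $I\in\calP(A,\delta)$ there is a Schwartz function $\phi_I$ with $\|\phi_I\|_1\lesssim1$ such that $\widehat{\phi_I}=1$ on $\theta_1(I)$ and $\supp\widehat{\phi_I}\subset\theta_{4d}(I)$. Consider the operator $(F_I)\mapsto\sum_I\phi_I*F_I$ from $\ell^2(L^p)$ to $L^p$. Its norm dominates $\Dec_p(A,\delta)$.

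For $p=\infty$ the norm is $O(\delta^{-1/2})$. For $p=2\kappa$ it is at most $\delta^{-o(1)}$, by Theorem~\ref{thm:finite}. Suppose that a point lies in $n$ of the sets $\theta_{4d}(I)$. Then it is interior to the corresponding sets $\theta_{4d+1}(I)$. Choosing these $n$ functions $f_I$ equal to each other, and the others zero, we see that $n^{1/2}\le\Dec_{2\kappa}(A,\delta,4d+1)\le\delta^{-o(1)}$. By Plancherel's theorem, the norm for $p=2$ is therefore at most $\delta^{-o(1)}$. The claim follows by complex interpolation.
\end{proof}

\begin{proof}[Proof of part \eqref{it:egorov}]
We use the deterministic form of Oseledets' theorem \cite[Proposition 1.3]{Rue79}. It implies that, if $(T_n)$ is a bounded sequence of matrices and the singular values of $T_n\cdots T_1$ are $2^{-ne_j+o(n)}$, then there is an orthonormal basis $u_1,\dots,u_d$ with $|T_n\cdots T_1u_j|=2^{-ne_j+o(n)}$.

Let $\gamma$ have exponents $\bfe$ at $t$, and let $G_nB$ be the John ellipsoid of $Z(I_n(t))$. These sets $Z(I_n(t))$ are nested, so $\|G_{n-1}^{-1}G_n\|\le\sqrt d$. We apply the above statement with $T_1=G_1^{\mathsf T}$ and $T_n=(G_{n-1}^{-1}G_n)^{\mathsf T}$ for $n\geq2$. If $L_t$ is the matrix with columns $u_j$, we get
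\[
D_{2^{-n}}^{-1}L_t^{-1}Z(I_n(t))\subset2^{o(n)}B.
\]
The set on the left has volume $2^{o(n)}$, so it also contains $2^{-o(n)}B$.

Let $\Lambda_n(t)$ be the infimum of all $\Lambda\ge2$ for which $\{t\}$ is $(2^{-n},\Lambda)$-regular. This function is measurable, because it only depends on $I_n(t)$. We have shown that $n^{-1}\log\Lambda_n\to0$ almost everywhere. By Egorov's theorem the convergence is uniform on sets of measure arbitrarily close to $1$, and these sets are uniformly regular.
\end{proof}

\section{Transversality}\label{sec:transverse}
In this section we prove Proposition~\ref{prop:projection}. For a tuple $\bft=(t_1,\dots,t_m)$ we write $v(\bft):=v(t_1)\wedge\dots\wedge v(t_m)$.

\subsection{Volumes}
For an integrable function $u:I\to\R^m$, the volume formula for zonoids \cite[Section 5.3]{Sch14} states that
\begin{equation}\label{eq:zonoid}
\vol\Bigl\{\int_Igu:|g|\le1\Bigr\}=\frac{2^m}{m!}\int_{I^m}|\det(u(t_1),\dots,u(t_m))|\dif\bft.
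\end{equation}
Let $\bfs$ be a $(d-m)$-tuple with $v(\bfs)\ne0$, and let $\Pi_\bfs$ be the orthogonal projection onto the orthogonal complement of $v(s_1),\dots,v(s_{d-m})$. Applying \eqref{eq:zonoid} to $\Pi_\bfs v$, we obtain
\begin{equation}\label{eq:projvol}
|v(\bfs)|\vol\Pi_\bfs Z(I)=\frac{2^m}{m!}\int_{I^m}|v(\bft)\wedge v(\bfs)|\dif\bft.
\end{equation}

\begin{lemma}\label{lem:omega}
Assume \eqref{eq:normal}. For every active interval $I$ and $1\le m\le d$,
\[
\omega_m(I):=\int_{I^m}|v(\bft)|\dif\bft\approx|I|^{\kappa_m}.
\]
\end{lemma}
\begin{proof}
Let $L$ be the matrix in \eqref{eq:regular} for some point of $A\cap I$. For $S\subset\{1,\dots,d\}$ let $P_S$ be the coordinate projection onto $\R^S$. Since $\|L^{\pm1}\|\lessapprox1$, we have
\[
|v(\bft)|\approx\sum_{|S|=m}\bigl|\det\bigl(P_SL^{-1}v(t_i)\bigr)_{i\le m}\bigr|.
\]
By \eqref{eq:zonoid} and \eqref{eq:regular},
\[
\omega_m(I)\approx\sum_{|S|=m}\vol P_SL^{-1}Z(I)\approx\sum_{|S|=m}|I|^{\sum_{j\in S}e_j}\approx|I|^{\kappa_m}.\qedhere
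\]
\end{proof}

\subsection{An inequality of Ptolemy type}
We recall Fischer's inequality for totally non-negative matrices \cite[Chapter II]{GK02}. If all minors of a square matrix $T$ are non-negative, and $T_{11},T_{22}$ are the square diagonal blocks of a $2\times2$ block decomposition of $T$, then $\det T\le\det T_{11}\det T_{22}$.

\begin{lemma}\label{lem:ptolemy}
Let $\gamma$ be convex and $1\le l<d$. Let $\bft,\bfm,\bfs,\bfn$ be tuples of lengths $l$, $d-l$, $d-l$, $l$, such that the entries of each tuple are smaller than those of the next. Then
\[
|v(\bft)\wedge v(\bfm)|\,|v(\bfs)\wedge v(\bfn)|\le|v(\bft)\wedge v(\bfs)|\,|v(\bfm)\wedge v(\bfn)|.
\]
\end{lemma}
\begin{proof}
We may assume that the left-hand side is non-zero and that each tuple is strictly increasing. Consider the $d\times2d$ matrix whose columns are the values of $v$ at all these points, in increasing order. After a linear change of coordinates it has the form $(\mathrm{Id}\mid X)$. By convexity, all its maximal minors are non-negative.

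Put $T_{ij}:=(-1)^{i-1}X_{d+1-i,j}$. By Laplace expansion, the minor of $T$ with rows $R$ and columns $S$ equals the maximal minor of $(\mathrm{Id}\mid X)$ that omits the columns $d+1-i$, $i\in R$, of $\mathrm{Id}$ and uses the columns $S$ of $X$. Hence $T$ is totally non-negative. Decompose $T$ with diagonal blocks of sizes $d-l$ and $l$. In the new coordinates $|v(\bft)\wedge v(\bfm)|=1$ and
\[
\det T=|v(\bfs)\wedge v(\bfn)|,\quad\det T_{11}=|v(\bft)\wedge v(\bfs)|,\quad\det T_{22}=|v(\bfm)\wedge v(\bfn)|.
\]
The claim is now Fischer's inequality.
\end{proof}

\begin{corollary}\label{cor:transverse}
Assume \eqref{eq:normal}, and let $I_*,J_*$ be separated. For $1\le l<d$, $\bft\in I_*^l$, and $\bfs\in J_*^{d-l}$ we have
\[
|v(\bft)|\,|v(\bfs)|\lessapprox|v(\bft)\wedge v(\bfs)|.
\]
\end{corollary}
\begin{proof}
We may assume that $v(\bft)$ and $v(\bfs)$ are non-zero and, by symmetry, that $I_*$ lies to the left of $J_*$. Choose active intervals $M,N$ of length $1/K$ such that $I_*,M,J_*,N$ are in increasing order. We integrate the inequality of Lemma~\ref{lem:ptolemy} over $\bfm\in M^{d-l}$ and $\bfn\in N^l$. By \eqref{eq:projvol} and $\int|v|\lesssim1$, this gives
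\[
|v(\bft)|\vol\Pi_\bft Z(M)\cdot|v(\bfs)|\vol\Pi_\bfs Z(N)\lesssim|v(\bft)\wedge v(\bfs)|.
\]
By \eqref{eq:regular}, both $Z(M)$ and $Z(N)$ contain a ball of radius $\gtrsim\Lambda^{-2}K^{-e_d}$. Hence both volumes are $\gtrapprox1$.
\end{proof}

\subsection{Choice of the projection}
\begin{proof}[Proof of Proposition~\ref{prop:projection}]
Since $|v(\bfs)|\,|\Pi_\bfs v(t)|=|v(t)\wedge v(\bfs)|$, we have
\[
\int_{J^{d-l}}|v(\bfs)|\Bigl(\int_J|\Pi_\bfs v(t)|\dif t\Bigr)\dif\bfs=\omega_{d-l+1}(J).
\]
By Lemma~\ref{lem:omega}, there is thus $\bfs\in J^{d-l}$ with $v(\bfs)\ne0$ and
\[
\int_J|\Pi_\bfs v|\le\frac{\omega_{d-l+1}(J)}{\omega_{d-l}(J)}\approx|J|^{e_{d-l+1}}.
\]
We take $\Pi:=\Pi_\bfs$ and let $H$ be its range. Then property \eqref{it:thin} holds.

For $\bft\in I_*^l$, the determinant of $\Pi v(t_1),\dots,\Pi v(t_l)$ in $H$ is a fixed multiple of $v(\bft)\wedge v(\bfs)$. All entries of $\bfs$ lie on the same side of $I_*$. So the convexity of $\gamma$ implies property \eqref{it:convex}.

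Let $t\in A\cap I_*$. By the Gram--Schmidt process, $\Pi L_t=O_tR$, where $O_t:\R^l\to H$ is an isometry and $R$ is an $l\times d$ matrix with $R_{ij}=0$ for $j<i$ and $\|R\|\lesssim\Lambda$. For $r\le1$, the entries $R_{ij}r^{e_j-e_i}$ of $(D'_r)^{-1}RD_r$ are $O(\Lambda)$. Let $I$ be active with $t\in I\subset I_*$. By \eqref{eq:regular}, the symmetric convex set
\[
Y:=(D'_{|I|})^{-1}O_t^{-1}\Pi Z(I)
\]
lies in a ball of radius $O(\Lambda^2)$. On the other hand, \eqref{eq:projvol}, Corollary~\ref{cor:transverse}, and Lemma~\ref{lem:omega} give
\[
\vol Y=|I|^{-\kappa_l}\vol\Pi Z(I)\gtrapprox|I|^{-\kappa_l}\omega_l(I)\approx1.
\]
Hence $Y\supset\Lambda^{-C}B$. This proves property \eqref{it:shape}.
\end{proof}

\section{Lower bounds}\label{sec:lower}
We prove part \eqref{it:lower} of Theorem~\ref{thm:main}. Suppose that $\calP(A,\delta)$ contains $n$ intervals $I$ with $\vol Z(I)\ge V>0$. For each of them, let $\widehat{f_I}\ge0$ be a bump function with integral $1$, adapted to the John ellipsoid of $Z(I)$ translated to a point of $\gamma(I)$. Then $\|f_I\|_p\lesssim V^{-1/p}$. All Fourier supports lie in a fixed bounded set, so $\operatorname{Re}f_I\ge1/2$ on a fixed ball around the origin. It follows that
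\begin{equation}\label{eq:knapp}
\Dec_p(A,\delta)\gtrsim n^{1/2}V^{1/p}.
\end{equation}
By Egorov's theorem, $A$ has a subset $A'$ of positive measure on which $\vol Z(I_k(t))=2^{-k\kappa+o(k)}$ uniformly. The intervals in $\calP(A',\delta)$ give $n\ge|A'|/\delta$ and $V=\delta^{\kappa+o(1)}$. Together with the trivial bound $\Dec_p(A,\delta)\ge1$, this completes the proof of Theorem~\ref{thm:main}.

\begin{remark}\label{rem:necessary}
In Example~\ref{ex:salem}, consider the intervals of length $\delta$ whose binary address has a proportion $\alpha+o(1)$ of ones. Their number is $\delta^{-\mathsf H(\alpha)+o(1)}$, where $\mathsf H$ is the binary entropy function. They satisfy $\vol Z(I)=\delta^{k(\alpha)+o(1)}$ with
\[
k(\alpha):=2-\alpha\log_2a-(1-\alpha)\log_2(1-a).
\]
Let $p=2\kappa=2k(1/2)$ and $a\ne1/2$. The function $\mathsf H(\alpha)/2-k(\alpha)/p$ vanishes at $\alpha=1/2$ and has non-zero derivative there, so it takes positive values. By \eqref{eq:knapp}, $\Dec_p([0,1),\delta)$ grows at least like a power of $1/\delta$. Thus the removal of a small set in Theorem~\ref{thm:main} cannot be avoided in general.
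\end{remark}

\section{Limit curves}\label{sec:hitchin}
In this section we prove Theorem~\ref{thm:hitchin}.

\subsection{Convexity}
The tangent line at $\xi^1(x)$ meets the hyperplane at infinity in $\xi^2(x)\cap\xi^d(y)$. Since $v$ is continuous, it suffices to show that these lines are independent for any distinct $x_1,\dots,x_d\ne y$. We order the points so that $y,x_1,\dots,x_d$ are cyclically ordered.

By a theorem of Fock and Goncharov \cite[Theorem 1.15]{FG06}, the map $\xi$ is positive. This means that there is a basis $b_0,\dots,b_d$ of $\R^{d+1}$ such that
\[
\xi^k(x_1)=\langle b_0,\dots,b_{k-1}\rangle,\qquad\xi^k(y)=\langle b_{d-k+1},\dots,b_d\rangle,\qquad\xi(x_i)=u_2\cdots u_i\,\xi(x_1).
\]
Here the $u_i$ are lower unitriangular matrices, all of whose minors are positive unless triangularity forces them to vanish. Hence $\xi^2(x_i)\cap\xi^d(y)$ is spanned by $u_2\cdots u_ib_1$. The wedge product of these $d$ vectors is $\Omega_d$, where
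\[
\Omega_1:=b_1,\qquad\Omega_k:=b_1\wedge u_{d-k+2}\Omega_{k-1}.
\]
The minor of each $u_i$ with rows $2,\dots,k$ and columns $1,\dots,k-1$ is positive. By induction, $\Omega_k$ has non-negative coordinates, and its coefficient at $b_1\wedge\dots\wedge b_k$ is positive. So $\Omega_d\ne0$.

\subsection{The shape of small arcs}
For boundaries of convex projective domains, the link between local shape and Lyapunov exponents is due to Crampon \cite{Cra14}. We give the version that we need.

Let $g_s$ be the geodesic flow. For $m\in T^1\mathbb H^2$ with forward endpoint $m^+$ and backward endpoint $m^-$, define the lines
\[
\ell_j(m):=\xi^{j+1}(m^+)\cap\xi^{d+1-j}(m^-),\qquad0\le j\le d,
\]
where $\xi^{d+1}:=\R^{d+1}$, and let $E_j(m):=\operatorname{Hom}(\ell_0(m),\ell_j(m))$. The affine chart complementary to $\xi^d(m^-)$, with origin $\xi^1(m^+)$, is canonically $E_1(m)\oplus\dots\oplus E_d(m)$. These spaces are constant along the flow.

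Fix a smooth $\rho$-equivariant family of Euclidean norms $\|\cdot\|_m$ on $\R^{d+1}$. It induces norms on the lines $E_j(m)$. There are H\"older functions $\varphi_j$ on $T^1\Sigma$ such that
\begin{equation}\label{eq:cocycle}
\|z\|_{g_sm}=\exp\Bigl(\int_0^s\varphi_j(g_rm)\dif r\Bigr)\|z\|_m,\qquad z\in E_j(m).
\end{equation}
Put $\psi_j:=\varphi_j-\varphi_{j-1}$ for $1\le j\le d$, noting that $\varphi_0=0$. The integral of $\psi_j$ over the closed geodesic of an element of $\pi_1\Sigma$ is the logarithm of the ratio of the moduli of the $j$-th and the $(j+1)$-st largest eigenvalue of its image under $\rho$. Let $P$ denote topological pressure. We use two results of Potrie and Sambarino \cite[Theorem B, Corollary 1.4, and Section 2]{PS17}.
\begin{enumerate}
\item[(PS1)] Each $\psi_j$ is cohomologous to a positive function, and $P(-\psi_j)=0$.
\item[(PS2)] If $P(-(\psi_1+\dots+\psi_d)/d)=0$, then $\rho$ is Fuchsian.
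\end{enumerate}

The rays from the base point of $m$ that make an angle at most $\pi/2$ with $m$ end in an arc of $\partial\mathbb H^2$. The point $m^+$ splits it into two closed halves $S^\pm(m)$. Let $Z^\pm(m)\subset\bigoplus_jE_j(m)$ be the set $Z$ associated with the arc $\xi^1(S^\pm(m))$; it does not depend on the parametrization. This set is equivariant and continuous in $m$. It has non-empty interior by the previous subsection. Since $T^1\Sigma$ is compact, $Z^\pm(m)$ is comparable to the box $\{\sum_jz_j:z_j\in E_j(m),\ \|z_j\|_m\le1\}$, uniformly in $m$.

Now use the upper half-plane model with $y=\infty$, so that $\gamma$ parametrizes $\xi^1(X)$ for a compact interval $X\subset\R$. Let $m_x$ be the downward unit vector at $x+i$, and
\[
\Phi_j(x,s):=\int_0^s\varphi_j(g_rm_x)\dif r.
\]
Then $S^\pm(g_sm_x)$ is the interval with endpoints $x$ and $x\pm e^{-s}$. By \eqref{eq:cocycle}, uniformly in $x\in X$ and $s\ge0$,
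\begin{equation}\label{eq:box}
Z^\pm(g_sm_x)\text{ is comparable to the box with sides }e^{-\Phi_j(x,s)}\text{ along }E_j(m_x).
\end{equation}
By (PS1) we have $\Phi_j\ge\Phi_1-O(1)$. The length of an arc is comparable to the diameter of its set $Z$. So, if $\nu$ is the pullback of arclength under $\xi^1$, then
\begin{equation}\label{eq:gibbs}
\nu(S^\pm(g_sm_x))\sim e^{-\Phi_1(x,s)}.
\end{equation}

\subsection{The exponents}
We use the following standard facts about H\"older potentials for the geodesic flow, see \cite{BR75,PP90}. Each potential has a unique equilibrium state, and the derivative of the pressure is integration against that state. Two potentials with the same equilibrium state are cohomologous up to a constant. Let $\mu$ be the equilibrium state of $-\varphi_1=-\psi_1$, and
\begin{equation}\label{eq:lyapunov}
\chi_j:=\int\varphi_j\dif\mu,\qquad e_j(\rho):=\chi_j/\chi_1.
\end{equation}
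By (PS1), $0<\chi_1<\dots<\chi_d$.

We claim that $\Phi_j(x,s)/s\to\chi_j$ for $\nu$-almost every $x\in X$. Cover $X$ by consecutive intervals $[x_k,x_k+e^{-s}]$ with $x_k\in X$. By H\"older continuity, $\Phi_j(\cdot,s)$ varies by $O(1)$ on each of them. For a small fixed $c>0$, the images of the vectors $m_{x_k}$ in $T^1\Sigma$ split into $O(1)$ sets that are $(s,c)$-separated. By \eqref{eq:gibbs} and the definition of pressure, for $\zeta\in\R$,
\[
\int_Xe^{\zeta\Phi_j(x,s)}\dif\nu(x)\lesssim\sum_ke^{\zeta\Phi_j(x_k,s)-\Phi_1(x_k,s)}\le e^{sP(\zeta\varphi_j-\varphi_1)+o(s)}.
\]
As $\zeta\to0$ we have $P(\zeta\varphi_j-\varphi_1)=\zeta\chi_j+o(\zeta)$. Chebyshev's inequality, with small $\zeta$ of both signs, shows that $\nu\{x\in X:|\Phi_j(x,s)-s\chi_j|>\epsilon s\}$ decays exponentially in $s$ for each $\epsilon>0$. The claim follows from the Borel--Cantelli lemma along integer $s$, since $\varphi_j$ is bounded.

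Let $x$ be an interior point of $X$ at which all these limits hold, and let $\gamma(t)=\xi^1(x)$. By \eqref{eq:gibbs}, the arc $\gamma(I_n(t))$ contains one of the arcs $\xi^1(S^\pm(g_sm_x))$ and is contained in the union of the two arcs $\xi^1(S^\pm(g_{s'}m_x))$, where both $s$ and $s'$ equal $n\chi_1^{-1}\log2+o(n)$. By \eqref{eq:box}, $\gamma$ has exponents $\bfe(\rho)$ at $t$.

\subsection{The case of equality}
Since $P(-\varphi_1)=0$, the entropy of $\mu$ equals $\chi_1$. The variational principle and $P(-\psi_j)=0$ give
\[
\chi_1\le\int\psi_j\dif\mu=\chi_j-\chi_{j-1},
\]
with equality exactly when $\mu$ is the equilibrium state of $-\psi_j$. Hence $e_j(\rho)\ge j$, and $2\kappa(\rho)\ge d(d+1)$.

Suppose that equality holds. Then all potentials $-\psi_j$ have equilibrium state $\mu$ and pressure zero, so they are all cohomologous to $-\psi_1$. By (PS2), $\rho$ is Fuchsian. Conversely, if $\rho$ is Fuchsian, then $\gamma$ is an affine image of an arc of the moment curve, and $e_j(\rho)=j$. This proves Theorem~\ref{thm:hitchin}.

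\appendix
\section{Takagi--Landsberg curves}\label{sec:takagi}
We verify the claims in Example~\ref{ex:takagi}. The determinant \eqref{eq:convex} is the product of a Vandermonde determinant and the divided difference $G[t_1,\dots,t_d]$. The latter is non-negative, because $G^{(d-2)}=h$ is non-decreasing. So $\gamma$ is convex.

Let $N_t$ be the matrix whose first $d-1$ columns are $v^{(j)}(t)/j!$, $0\le j\le d-2$, and whose last column is $(0,\dots,0,1)^{\mathsf T}$. Here $G^{(d-2)}$ stands for $h$ at every point. The matrices $N_t$ are lower unitriangular and uniformly bounded, and hence so are their inverses. Let $I=[c,c+r)$ be dyadic, $r=2^{-n}$, and $0\le s<1$. Then $h(c+rs)=h(c)+a^nh(s)$. Integrating $d-2$ times, we get
\[
G(c+rs)=\sum_{j=0}^{d-2}G^{(j)}(c)\frac{(rs)^j}{j!}+r^{e_d-1}G(s).
\]
Together with the binomial theorem, these identities give
\[
r\,v(c+rs)=N_cD_r\,v(s),\qquad N_{c+rs}D_r=N_cD_rN_s.
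\]
Thus, for $t=c+rs\in I$,
\[
Z(I)=N_cD_rZ([0,1))=N_tD_rN_s^{-1}Z([0,1)).
\]
Since $h$ is not almost everywhere constant, $Z([0,1))$ has non-empty interior. So \eqref{eq:regular} holds with $L_t=N_t$ and a constant $\Lambda$, at all points and all scales.

\begin{proof}[Proof of Corollary~\ref{cor:digits}]
We may assume that $N=2^n$. Take $d=2$ and $a=1/b$ in Example~\ref{ex:takagi}, so that $\kappa=2+\log_2b$. For integers $0\le m<N$ and $0\le u<1$ we have $h((m+u)/N)=b^{-n}(h_b(m)+h(u))$. With $\gamma(0)=0$, this gives
\[
\gamma(m/N)=\Bigl(\frac mN,\ (2b)^{-n}\Bigl(S_b(m)+m\int_0^1h\Bigr)\Bigr).
\]
Hence the system is equivalent to $\sum_i\gamma(m_i/N)=\sum_i\gamma(n_i/N)$. Let $\phi\ne0$ be a Schwartz function with compact Fourier support. For large $R$, we apply Theorem~\ref{thm:main} with $A=[0,1)$, $\delta=1/N$, and $p=2s$ to the functions $e^{2\pi ix\cdot\gamma(m/N)}\phi(x/R)$. We raise \eqref{eq:dec} to the power $2s$, divide by $R^2\|\phi\|_{2s}^{2s}$, and let $R\to\infty$. The left-hand side converges to the number of solutions, and the right-hand side is $O(N^{s+2s\Gamma+\epsilon})$.
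\end{proof}

\end{document}
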